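\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[lined,boxed]{algorithm2e}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\def\OPT{\mathrm{OPT}}
\def\mov{\mathrm{mov}}
\def\viol{\mathrm{viol}}
\def\out{\mathrm{out}}
\def\gain{\mathrm{gain}}
\def\soft{\mathrm{soft}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Online 2-SAT and Cut Problems with\\ Polylogarithmic Competitive Recourse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the online problem of maintaining an assignment to $n$ Boolean variables. Each step brings a set of clauses with at most two literals, which may be hard or carry a penalty, and the algorithm pays the penalties it incurs plus the number of variables it flips. We give a randomized $O(\log^{16} n)$-competitive algorithm. The ratios known before were at least linear in $n$, even for cuts and for $2$-colorings. Part of the proof resembles the phase analysis of Nagarajan and Shen for sums of $\ell_q$-norms, but our solutions can both increase and decrease. The ratio is $\Omega(n)$ for deterministic algorithms, and also for randomized algorithms once clauses may have three literals. As applications we obtain polylogarithmic competitive recourse for (i) fully dynamic $2$-recoloring and (ii) dynamic minimum cut, multicut and correlation clustering.
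\end{abstract}

\section{Introduction}
A basic task in online optimization is to keep a good solution to a changing instance while modifying that solution as little as possible. If the solution is a vector of $n$ bits, this is a metrical task system~\cite{BLS92} on the hypercube, and the general tools give ratios polynomial in $n$. The ratio is $O(n^2)$ for arbitrary costs~\cite{BCLL21}, and $O(n)$ for the fractional problem with convex costs~\cite{AGGT21,Sel20}. Far better bounds hold for covering and packing constraints, where multiplicative updates give logarithmic ratios~\cite{BCN14,BBLS23}. These have led to algorithms for dynamic set cover, load balancing and matching whose recourse is competitive with that of the best offline sequence of solutions~\cite{BBLS23}.

Those results rely on the constraints having non-negative coefficients. The simplest constraints outside this class tie two bits together, as in $x_a\le x_b$ or $x_a\ne x_b$. They are the constraints behind cuts and $2$-colorings, and here the known bounds are linear. For instance, a bipartite graph can be kept properly $2$-colored with $O(\log n)$-competitive recourse when edges only arrive~\cite{AMPT22}. When edges can also expire, the known ratio is $O(n\log n)$, and deterministic algorithms cannot beat $\Omega(n)$~\cite{AMPT22,RW24}. Likewise, minimum cut with switching costs is solvable exactly offline~\cite{BEK20}, while the best online ratio we know of is the $O(n)$ given by convex function chasing. To our knowledge, it has been open whether randomization gives an $o(n)$ ratio for either problem.

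In this paper we show that it gives a polylogarithmic ratio for both, and in fact for every cost that is a sum of non-negative terms on two bits each. In particular, one can maintain a satisfying assignment of a fully dynamic $2$-CNF formula with polylogarithmic competitive recourse. One may ask whether terms on three bits can be allowed as well. They cannot: for $3$-CNF formulas every randomized algorithm has ratio $\Omega(n)$.

\subsection{Our Results and Techniques}
There are $n\ge2$ Boolean variables with an initial assignment $x^0$. Step $t$ reveals a set of clauses, each having at most two literals and a weight in $[0,\infty]$. Clauses of infinite weight are \emph{hard}, and those of any one step are assumed to be simultaneously satisfiable. Let $f_t(x)$ be the weight of the clauses of step $t$ that $x$ violates. The algorithm sees $f_t$ and then chooses $x^t\in\{0,1\}^n$. Its total cost is
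\begin{equation}\label{eq:problem}
\sum_t \Big(f_t(x^t)+\|x^t-x^{t-1}\|_1\Big).
\end{equation}
Every non-negative function of two bits is a weighted sum of clause violations, so \eqref{eq:problem} covers all pairwise costs. We write $\OPT$ for the offline minimum of~\eqref{eq:problem}. The adversary is oblivious.

\begin{theorem}\label{thm:main}
There is a randomized online algorithm for \eqref{eq:problem} with expected cost $O(\log^{16}n)\cdot(\OPT+n)$. It satisfies all hard clauses with probability one.
\end{theorem}

The bound does not depend on the weights or on the number of steps. The next theorem shows that both randomization and the restriction to two literals are necessary.

\begin{theorem}\label{thm:lower}
The competitive ratio for \eqref{eq:problem} is $\Omega(n)$ for deterministic algorithms and $\Omega(\log n)$ for randomized algorithms. If hard clauses may have three literals, it is $\Omega(n)$ for randomized algorithms.
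\end{theorem}

We have not optimized the exponent $16$, and the exact ratio remains open. Our results concern competitive ratios only. The algorithm uses exact fixed points, and we claim no bound on its running time.

\paragraph{Limitations of previous approaches}
An implication $x_a\le x_b$ can be written with packing and covering constraints by adding variables for the complements. The algorithm of~\cite{BBLS23} may violate packing constraints by a factor $1+\eps$, so it only ensures $x_a\le x_b+O(\eps)$. Along a chain of about $1/\eps$ implications the value can then fall from $1$ to $0$. Avoiding this takes $\eps=O(1/n)$, and the ratio of~\cite{BBLS23} grows with $1/\eps$.

Another natural plan is to compute a fractional solution of low cost, ignoring movement, and to follow it lazily. If each coordinate is refreshed only after it has drifted by a constant, little movement is needed. But two nearby coordinates are then refreshed at different times. Their order can be reversed, which breaks an implication between them. So we need a lazy solution that preserves small differences between coordinates, at every scale.

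\paragraph{Our approach}
Part of our proof resembles the analysis of Nagarajan and Shen~\cite{NS17} for online covering with a sum of $\ell_q$-norms. The gradient of that objective is not monotone. They treat each norm separately, split its history into phases in which the normalizing factor of its gradient is essentially frozen, and count the phases with a potential.

We keep a metric $d$ on the literals, which forecasts how likely the offline solution is to separate each pair. For every literal $u$ and every $q$ in a geometric sequence, we consider the $\ell_q$-norm of the vector $(e^{-d(u,x)})_x$. The gradient of its logarithm is a probability distribution on the points within distance about $1/q$ of $u$. We store a frozen copy of this gradient and update it only when it is off by a constant factor. We also freeze the differences $d(x,w)-d(y,w)$, to a precision that depends on the scale.

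In~\cite{NS17} the phases are few because the variables only increase. Here distances move in both directions, so we need another way to count. We choose $d$ by a fixed-point argument which ensures that every update raises a potential, while the potential can fall only when the offline solution moves.

Finally we rebuild approximate distances from the frozen data alone, as a telescoping sum over scales. The rebuilt distances change only at updates, and they preserve the difference between any two points up to scaling and a small relative error. Errors do not accumulate across scales, because the balls around a point can double in size only $\log n$ times.

\paragraph{Applications}
Section~\ref{sec:apps} has two applications.

{\bf Fully dynamic recoloring.} We keep a bipartite graph properly $2$-colored under edge insertions and deletions with ratio $O(\log^{16}n)$, in place of $O(n\log n)$. See Theorem~\ref{thm:color}.

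{\bf Dynamic cuts.} We maintain an exact minimum $s$--$t$ cut of a changing directed graph with polylogarithmic competitive recourse. Against an offline solution that only keeps its cut below a given budget, we stay within $1+\eps$ times that budget in expectation. We also obtain competitive recourse for multicut and weighted correlation clustering. See Theorems~\ref{thm:cut} and~\ref{thm:cc}.

\subsection{Related Work}
Optimization over time with switching costs was studied for covering problems and matroids in~\cite{BCN14,GTW14}. The closest general result to ours is the algorithm for chasing positive bodies~\cite{BBLS23}. Some structure is needed for a polylogarithmic bound, since chasing arbitrary convex bodies in $\ell_1^n$ has ratio $\Omega(\sqrt n)$~\cite{BKLLS20}. Pairwise requests also appear in balanced graph partitioning~\cite{ABLPS20,RSZ23} and capacitated recoloring~\cite{RW24}. Those problems have capacity constraints, which we do not consider.

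The phases of~\cite{NS17} were extended to other norms in~\cite{KMS24}. Several of our ingredients come from earlier work. Viewing an online solution as a forecast of the offline optimum is the principle behind posterior matching~\cite{KMPS26}. Choosing a forecast as a fixed point, so that it passes a continuous test, is the method of defensive forecasting and deterministic calibration~\cite{VTS05,KF08}. Shifted entropy was used as a regularizer in~\cite{BCN14}, and lazy projection onto an interval was used in~\cite{LWAT13}. Telescoping ball growth over scales is familiar from~\cite{FRT04}. Our rounding combines repeated random thresholds~\cite{KT02} with exponential clocks~\cite{BNS13,MPX13}.

\section{Preliminaries}\label{sec:prelim}
We first state a deterministic tracking theorem and derive Theorem~\ref{thm:main} from it. We then prove Theorem~\ref{thm:lower}. The tracking theorem is proved in Section~\ref{sec:algo}.

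\paragraph{The tracking problem.}
Let $V$ be a set of $N\ge2$ points, let $o\notin V$ be a root, and put $V^+=V\cup\{o\}$. A \emph{metric} always means a pseudometric on $V^+$ with values in $[0,1]$. A \emph{labeling} $\sigma$ gives a label to each point of $V^+$, where the label of $o$ is fixed once and for all. It defines the metric $d_\sigma(u,v)=\mathbf 1[\sigma(u)\ne\sigma(v)]$. Let $|\sigma-\sigma'|$ be the number of points on which two labelings differ.

Step $t$ reveals a non-empty compact convex set $K_t$ of metrics and an affine function $\lambda_t$ that is non-negative on $K_t$. A \emph{benchmark} is a sequence of labelings $\sigma_1,\dots,\sigma_T$ with $d_{\sigma_t}\in K_t$. Its cost is
$$B=\sum_{t=1}^T\lambda_t(d_{\sigma_t})+\sum_{t=2}^T|\sigma_t-\sigma_{t-1}|.$$
We use the parameters
$$L=\lceil\log_2N\rceil+1,\quad \kappa=\frac1{4000N},\quad \beta=3+\ln\frac1\kappa,\quad W=(L+1)\beta+2,\quad \rho=\frac1{8W}.$$
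Note that $W=O(\log^2N)$ and $e^{-W/2}\le\kappa$.

In each step the tracking algorithm outputs a metric $d\in K_t$, \emph{proxy distances} $h(u,w)$ for $u\in V$ and $w\in V^+$, and \emph{prices} $c(w)\in[0,W]$ for $w\in V$. For $u,w\in V$ define
$$p(u,w)=e^{-h(u,w)/\rho-c(w)},\qquad q(u,w)=\frac{p(u,w)}{\sum_{x\in V}p(u,x)}.$$
Throughout the paper, unprimed quantities refer to the current step and primed ones to the previous step. A superscript $t$ names the step when needed. The movement of $u$ in a step is
$$\mov(u)=\frac{|h(u,o)-h'(u,o)|}{\rho}+\sum_{w\in V}\big(q(u,w)+q'(u,w)\big)\min\Big\{1,\Big|\ln\frac{p(u,w)}{p'(u,w)}\Big|\Big\}.$$

\begin{theorem}\label{thm:track}
For each $\delta\in(0,1]$ there is a deterministic tracking algorithm with the following properties.
\begin{enumerate}
\item[(a)] In every step, $|h(u,w)-d(u,w)|\le\delta\rho$ for all $u\in V$ and $w\in V^+$.
\item[(b)] In every step, for all $a,b\in V$ there is $\gamma\in[0,1]$ such that for all $w\in V^+$,
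$$\big|h(a,w)-h(b,w)-\gamma\,(d(a,w)-d(b,w))\big|\le\delta\gamma\, d(a,b).$$
\item[(c)] For every benchmark of cost $B$,
$$W\sum_t\lambda_t(d^t)+\sum_t\sum_{u\in V}\mov^t(u)\le O(\delta^{-3}\log^{16}N)\cdot(B+N).$$
\end{enumerate}
\end{theorem}

By (a) and the range of the prices,
\begin{equation}\label{eq:tail}
p(u,w)/p(u,u)\le \exp\big(W+2-8W\,d(u,w)\big).
\end{equation}

\paragraph{Reducing \eqref{eq:problem} to tracking.}
Let $V$ be the set of $2n$ literals. An assignment labels each literal by its truth value, and $o$ has the label true. Write each clause as an implication $a\to b$ between literals; a unit clause $b$ becomes $\bar b\to b$. Define
\begin{equation}\label{eq:viol}
\viol(a,b)=\tfrac12\big(d(a,b)+d(b,o)-d(a,o)\big).
\end{equation}
For the metric of an assignment, this is $1$ if $a$ is true and $b$ is false, and $0$ otherwise. Let $K_t$ be the convex hull of the metrics of the assignments that satisfy the hard clauses of step $t$. Let $\lambda_t$ be the weighted sum of $\viol$ over the other clauses. Every $d\in K_t$ has $d(u,\bar u)=1$ and $\viol(\bar b,\bar a)=\viol(a,b)$, and $\viol$ vanishes on the hard clauses. The offline optimum is a benchmark of cost at most $2\,\OPT$. So Theorem~\ref{thm:main} follows from Theorem~\ref{thm:track}(c) with $\delta=1/3$ and the next lemma. The first step costs at most $n$ flips.

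\begin{lemma}\label{lem:round}
The output for $\delta=1/3$ can be rounded online so that, in every step, an implication $a\to b$ is violated with probability at most $64\,\viol(a,b)/\rho$. The variable with literals $u,\bar u$ flips with probability at most $16(\mov(u)+\mov(\bar u))$.
\end{lemma}
\begin{proof}
At the start, draw an infinite sequence of independent \emph{rounds}, to be reused in all steps. A round consists of independent rate-one exponential variables $E_w$ for $w\in V$, and a threshold $\vartheta$ uniform in $[0,1]$. For a given round and step, put
$$Y(u)=\min_{w\in V}\ln\frac{E_w}{p(u,w)}+\frac{2h(u,o)}\rho,\qquad Z(u)=Y(\bar u)-Y(u).$$
The minimizing $w$ has distribution $q(u,\cdot)$. The round \emph{decides} the variable of $u$ if $|Z(u)|>\vartheta$, and then it makes the literal with positive $Z$ true. Each variable takes its value from the first round that decides it.

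\smallskip\noindent{\bf Number of rounds.}
Restrict the minimum in $Y(u)$ to the points $w$ with $d(u,w)<1/2$. By~\eqref{eq:tail}, this changes $Y(u)$ with probability at most $Ne^{2-3W}\le1/8$. The restricted minima for $u$ and $\bar u$ use disjoint sets of points. Their difference is therefore a shifted logistic variable, whose density is at most $1/4$. Hence $|Z(u)|>1$ with probability at least $\frac12-\frac28=\frac14$. So a variable is decided almost surely, and the expected number of rounds needed is at most $4$.

\smallskip\noindent{\bf Violations.}
Apply Theorem~\ref{thm:track}(b) with $w$ and with $o$. Since $d(b,w)-d(a,w)\le d(a,b)$ and $3\delta=1$,
$$\big(h(b,w)+2h(b,o)\big)-\big(h(a,w)+2h(a,o)\big)\le\gamma\big(2d(a,b)+2d(b,o)-2d(a,o)\big)\le4\,\viol(a,b).$$
Put $\zeta=4\,\viol(a,b)/\rho$. Then $Y(b)\le Y(a)+\zeta$, and in the same way $Y(\bar a)\le Y(\bar b)+\zeta$. So $Z(b)\ge Z(a)-2\zeta$ in every round.

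Suppose that $a$ ends up true and $b$ false, and consider the first round that decides either of them. In that round $Z(b)\le\vartheta<Z(a)$ or $Z(b)<-\vartheta\le Z(a)$. In any given round this has probability at most $4\zeta$, independently of the earlier rounds. Summing over the rounds until $a$ is decided gives $16\zeta$.

\smallskip\noindent{\bf Flips.}
Two minima differ by at most the larger of the differences at their two minimizers. So $\E\min\{1,|Y(u)-Y'(u)|\}\le2\,\mov(u)$. A round treats the variable differently in two consecutive steps only if $\vartheta$ or $-\vartheta$ lies between $Z(u)$ and $Z'(u)$. This has probability at most $2\,\E\min\{1,|Z(u)-Z'(u)|\}\le4(\mov(u)+\mov(\bar u))$. Summing over the rounds until the variable is decided in the current step proves the claim.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:lower}.}
The hard clauses $x_1\ge x_2\ge\dots\ge x_n$ leave $n+1$ assignments, which form a line under Hamming distance. Each of them is the only one violating one of the clauses $x_1$, $\bar x_n$ and $x_j\to x_{j+1}$. So \eqref{eq:problem} contains all task systems on this line. On every $M$-point metric, task systems have deterministic ratio at least $2M-1$~\cite{BLS92} and randomized ratio $\Omega(\log M)$~\cite{BCR23}.

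For three literals we use low-density parity-check codes~\cite{Gal63}. For some length $M=\Theta(n)$, there is a binary linear code of dimension $k=\Omega(n)$ and minimum distance $\Omega(n)$ that is defined by $O(M)$ parity checks of constant size. Using auxiliary variables for partial sums, express these checks by $3$-clauses on at most $n$ variables. Include these as hard clauses in every step.

Fix $k$ coordinates on which the codewords take all $2^k$ values. An epoch draws $k$ uniform bits, and its $j$-th step fixes the first $j$ of these coordinates by hard unit clauses. In each step after the first, the algorithm must change its codeword with probability $1/2$. So it pays $\Omega(n^2)$ per epoch in expectation, while the offline solution pays at most $n$. Repeating independent epochs proves the bound. \qed

\section{Algorithm and analysis}\label{sec:algo}
We now prove Theorem~\ref{thm:track}. Set
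$$C=4e^6,\quad G=141L\lceil\log_28W\rceil,\quad\theta=\frac{\delta}{16CG},\quad\eta=\frac\theta{8W},\quad\eps=\frac\theta{10},$$
so that $4\eta W+5\eps=\theta$ and $4CG\theta\le1/4$. For each \emph{scale} $i=0,1,2,\dots$ set
$$\rho_i=2^{-i}\rho,\qquad r_i=W\rho_i=2^{-i}/8,\qquad H_i=24r_i,\qquad\omega_i=(1-\eta)^i.$$

\paragraph{The frozen state.}
For each scale $i$ the algorithm stores a row-stochastic $V\times V$ matrix $P_i$. It also stores a \emph{table} with an entry $\tau_i(x,y,w)$ for each $x\in V$ and $y,w\in V^+$. The \emph{price} of $x$ at scale $i$ is the column sum $c_i(x)=\sum_uP_i(u,x)$. Let $\varphi(z)=(z+\kappa)\ln(z+\kappa)-z$ and
$$\Theta_i(d;P)=-\sum_{u,x}P(u,x)\frac{d(u,x)}{\rho_i}-\sum_{u,x}\varphi(P(u,x))-\frac12\sum_x\Big(\sum_uP(u,x)\Big)^2.$$
Without the last term and with $\kappa=0$, row $u$ of the maximizing $P$ would be the gradient of $\ln\|(e^{-d(u,x)})_x\|_{1/\rho_i}$ with respect to $-d(u,\cdot)$. The shift $\kappa$ makes the rows local. The last term stops any one point from serving too many rows.

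Write $D(x,y,w)=d(x,w)-d(y,w)$. Given a new metric $d$, the state is updated as follows:
\begin{align}
P_i&=\text{the row-stochastic $P$ maximizing }\Theta_i(d;P)-\|P-P_i'\|_1,\label{eq:P}\\
\tau_i(x,y,w)&=\text{the number within $\eps\rho_i$ of $D(x,y,w)$ that is closest to }\tau_i'(x,y,w).\label{eq:tau}
\end{align}
Here $\|\cdot\|_1$ is the entrywise norm. The objective in~\eqref{eq:P} is strictly concave, so both updates are unique and continuous in $d$. Initially $d=0$, the tables are zero, and all entries of each $P_i$ equal $1/N$.

\paragraph{The potential.}
For $j\ge1$ let $\pi_j(u,\cdot)=P_j(u,\cdot)$, with $\pi_j(u,o)=0$. Let $\pi_0(u,w)=P_0(u,w)+1/N$ for $w\in V$, and $\pi_0(u,o)=1$. Each $\pi_j(u,\cdot)$ has mass at most $3$. For $0\le j\le i$ define weights on the entries of $\tau_i$ by
$$\mu_{j,i}(u;x,y,w)=\begin{cases}P_{i+1}(u,x)\,P_i(u,y)\,\pi_j(u,w)&\text{if }i>j,\\ P_{i+1}(u,x)\,\mathbf 1[y=w]\,\pi_j(u,w)&\text{if }i=j,\end{cases}$$
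where $P_i(u,o)=0$. The \emph{score} of a stored value $\tau$ against a true value $D$ is $\psi_i(D,\tau)=sD-H_is^2/2$, where $s$ is $\tau/H_i$ clipped to $[-1,1]$. Let
\begin{align*}
\Gamma_{j,i}(d)&=\sum_{u,x,y,w}\mu_{j,i}(u;x,y,w)\,\psi_i\big(d(x,w)-d(y,w),\,\tau_i(x,y,w)\big),\\
\Phi(d)&=2100W\sum_{i\ge0}(i+1)\omega_i\,\rho_i\Theta_i(d;P_i)+\sum_{0\le j\le i}\omega_i\,\Gamma_{j,i}(d).
\end{align*}
For a fixed state, $\Phi$ is an \emph{affine} function of $d$.

\paragraph{The proxy distances.}
For $s\in\R^V$ let $\soft(s)$ be the probability vector with entries $(e^{\xi-s(w)}-\frac1{2N})^+$, where $\xi$ is the unique normalizing constant. For each $u\in V$ we look for probability vectors $Q_1,Q_2,\dots$ on $V$ that solve
\begin{align}
h_j(u,w)&=\sum_xQ_{j+1}(x)\,\tau_j(x,w,w)+\sum_{i>j}\frac{\omega_i}{\omega_j}\sum_{x,y}Q_{i+1}(x)Q_i(y)\,\tau_i(x,y,w)&&(j\ge0),\label{eq:h}\\
Q_j&=\soft(s_j),\quad\text{where }s_j(w)=\max\{1,h_j(u,w)/\rho_j\}+c_j(w)&&(j\ge1).\label{eq:Q}
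\end{align}
These equations involve only the frozen state. The maximum in~\eqref{eq:Q} makes $s_j(w)$ insensitive to $h_j(u,w)$ when $w$ is very close to $u$.

\medskip
\begin{algorithm}[H]
\LinesNumbered
When $K_t$ and $\lambda_t$ arrive, let $\Phi[\hat d\,]$ denote the potential that results from applying \eqref{eq:P} and \eqref{eq:tau} with a candidate $\hat d\in K_t$\;
Choose $d\in K_t$ that minimizes the affine function $\lambda_t+\Phi[d]-\Phi'$ over $K_t$\;
Update the state by \eqref{eq:P} and \eqref{eq:tau} with this $d$\;
For each $u$, take a solution of \eqref{eq:h} and \eqref{eq:Q} with $Q_j\le C\,P_j(u,\cdot)$ for all $j\ge1$\;
Output $d$, $h=h_0$ and $c=c_0$\;
\caption{Tracking algorithm}
\end{algorithm}
\medskip

Line 2 is a fixed-point condition, since $d$ also determines the function being minimized. To see that it can be met, let $F(\hat d)$ be the gradient of the affine function $\lambda_t+\Phi[\hat d\,]-\Phi'$. The series defining $F$ converges uniformly, so $F$ is continuous. By Brouwer's theorem, the map sending $\hat d$ to the Euclidean projection of $\hat d-F(\hat d)$ onto $K_t$ has a fixed point. Any such point satisfies line 2. Line 4 is justified in Lemma~\ref{lem:exist}, and it is also carried out for the initial state.

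We begin with two facts about the frozen gradients.

\begin{lemma}\label{lem:P}
At every step and scale, $P_i(u,x)=(z(u,x)-\kappa)^+$, where for some numbers $\xi_u$,
$$\big|\ln z(u,x)-\big(\xi_u-d(u,x)/\rho_i-c_i(x)\big)\big|\le1.$$
Moreover $c_i(x)\le W$, and $P_i(u,x)>0$ only if $d(u,x)\le r_i$.
\end{lemma}
\begin{proof}
The initial state has these properties. In later steps, the first claim is the optimality condition for~\eqref{eq:P}. Indeed $\varphi$ has derivative $\ln(z+\kappa)$, the number $\xi_u$ is the multiplier of row $u$, and the subgradients of the $\ell_1$ term have entries in $[-1,1]$.

Since $z(u,u)\le1+\kappa\le e$, we have $\xi_u\le c_i(u)+2$. If $P_i(u,x)>0$ then $z(u,x)>\kappa$, and so
\begin{equation}\label{eq:supp}
d(u,x)/\rho_i+c_i(x)\le c_i(u)+\beta.
\end{equation}
Let $c^*$ be the largest price and $S_k=\{x:c_i(x)\ge c^*-k\beta\}$. By~\eqref{eq:supp}, only rows in $S_{k+1}$ put mass on $S_k$. Hence $|S_{k+1}|\ge(c^*-k\beta)|S_k|$. If $c^*\ge L\beta+2$, this gives $|S_L|\ge2^L>N$, which is impossible. So $c^*\le W-\beta$, and \eqref{eq:supp} gives the bound on $d(u,x)$.
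\end{proof}

\begin{lemma}\label{lem:growth}
Let $\out_i(u)$ be the mass that $P_i(u,\cdot)$ puts on points $x$ with $d(u,x)>\rho_i/4$. Then $\sum_{i\ge0}\out_i(u)\le G$.
\end{lemma}
\begin{proof}
Let $n_i^-$ and $n_i^+$ count the points of $V$ within distance $\rho_i/4$ and $2r_i$ of $u$, respectively. We claim that $\out_i(u)\le141\log_2(n_i^+/n_i^-)$. This is clear if $n_i^+>2n_i^-$, so assume otherwise.

Only rows within distance $2r_i$ of $u$ put mass on the $n_i^-$ inner points. So the average price of these points is at most $2$. By Jensen's inequality, the sum of $z(u,x)$ over them is at least $n_i^-e^{\xi_u-13/4}$. This sum is also at most $1+\kappa N\le2$. Therefore every entry of row $u$ is at most $e^{\xi_u+1}\le141/n_i^-$. It follows that $\out_i(u)\le141(n_i^+/n_i^--1)$, and the claim holds because $y-1\le\log_2y$ on $[1,2]$.

For $k=\lceil\log_28W\rceil$ we have $n^+_{i+k}\le n_i^-$. So $\sum_i\log_2(n_i^+/n_i^-)$ telescopes to at most $k\log_2N$.
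\end{proof}

The next lemma is analogous to the counting of phases in~\cite{NS17}. We measure the updates made in one step by
\begin{align*}
m_i(u)&=\sum_x|P_i(u,x)-P_i'(u,x)|\,\big(r_i+d(u,x)\big),\\
e_{j,i}(u)&=\sum_{x,y,w}\mu'_{j,i}(u;x,y,w)\,|\tau_i(x,y,w)-\tau_i'(x,y,w)|,\\
\gain&=\sum_u\Big(\sum_i(i+1)\omega_i\,m_i(u)+\frac{\eps}{24W}\sum_{j\le i}\omega_i\,e_{j,i}(u)\Big).
\end{align*}
Call $x$ \emph{far} for $(u,i)$ if $d(u,x)>r_i$. Such a point has $P_i(u,x)=0$. So
\begin{equation}\label{eq:m}
\|P_i(u,\cdot)-P'_i(u,\cdot)\|_1\le\frac{m_i(u)}{r_i}\qquad\text{and}\qquad\sum_{x\text{ far}}P_i'(u,x)\,d(u,x)\le m_i(u).
\end{equation}

\begin{lemma}\label{lem:gain}
For every benchmark of cost $B$, we have $\sum_t(\lambda_t(d^t)+\gain^t)\le O(W^2/\eta^2)\cdot(B+N)$.
\end{lemma}
\begin{proof}
We first show that $\Phi(d)-\Phi'(d)\ge\gain$ in every step.

\smallskip\noindent{\bf Updating the matrices.}
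Let $I=\Theta_i(d;P_i)-\Theta_i(d;P_i')$ and $X=\|P_i-P_i'\|_1$. By~\eqref{eq:P}, $X\le I$. Let $J=\sum_u\sum_{x\text{ far}}P_i'(u,x)d(u,x)$. The first term of $\Theta_i$ increases by at least $J/\rho_i-WX$. Each of the other two terms changes by at most $WX$, because $\varphi$ is $\beta$-Lipschitz on $[0,1]$ and prices are at most $W$. So $J\le(1+3W)\rho_iI$, and
$$\sum_um_i(u)\le2r_iX+J\le6W\rho_iI.$$
Hence the first sum in $\Phi$ increases by at least $350M$, where $M=\sum_u\sum_i(i+1)\omega_im_i(u)$.

\smallskip\noindent{\bf Updating the tables.}
Keep the old weights $\mu'$ and change the tables. Consider an entry of positive old weight. Its old true value has $|D'|\le d'(x,y)\le2^{-i}$. This follows from Lemma~\ref{lem:P}, except when $i=j=0$, where it is trivial. So $|\tau'|\le2H_i/3$.

By symmetry assume that $\tau>\tau'$, so that $D=\tau+\eps\rho_i$. The score increases by
$$\frac1{H_i}\int_{\tau'}^{\min\{\tau,H_i\}}(D-z)\,dz.$$
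If $\tau\le H_i$, this is at least $\frac{\eps\rho_i}{H_i}(\tau-\tau')=\frac\eps{24W}(\tau-\tau')$. Otherwise the interval has length at least $H_i/3$ and the integrand has average at least $(\tau-\tau')/2$, so the increase is at least $(\tau-\tau')/6$. Thus $\Gamma_{j,i}(d)$ increases by at least $\frac\eps{24W}\sum_ue_{j,i}(u)$.

\smallskip\noindent{\bf Updating the weights.}
Now change $\mu'$ to $\mu$, for fixed $u,j,i$. Each score has absolute value at most $d(x,y)+12r_i$. If $i=j=0$ then $d(x,y)\le8r_i$. In all other cases $d(x,y)$ is at most $8r_i$, plus $d(u,x)$ if $x$ is far for $(u,i+1)$, plus $d(u,y)$ if $y$ is far for $(u,i)$. An entry with such a far point has new weight zero. By~\eqref{eq:m}, and omitting the argument $u$, the loss is at most
$$20r_i\Big(\frac{3m_{i+1}}{r_{i+1}}+\frac{3m_i}{r_i}+\frac{m_j}{r_j}\Big)+3m_{i+1}+3m_i=123m_{i+1}+63m_i+20\cdot2^{j-i}m_j.$$
Multiply by $\omega_i$ and sum over $u$ and $j\le i$. As $\omega_i\le2\omega_{i+1}$, the total loss is at most $(246+63+40)M=349M$. Adding the three contributions gives $\Phi(d)-\Phi'(d)\ge\gain$.

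\smallskip\noindent{\bf Combining across steps.}
By line 2 of the algorithm,
$$\lambda_t(d^t)+\gain^t\le\lambda_t(d_{\sigma_t})+\Phi^t(d_{\sigma_t})-\Phi^{t-1}(d_{\sigma_t}).$$
Put $\sigma_0=\sigma_1$. The potential terms on the right sum to
$$\Phi^T(d_{\sigma_T})-\Phi^0(d_{\sigma_0})+\sum_t\big(\Phi^{t-1}(d_{\sigma_{t-1}})-\Phi^{t-1}(d_{\sigma_t})\big).$$
Relabeling one point $v$ affects only the distances from $v$. It changes $\rho_i\Theta_i$ by at most $1+c_i(v)\le1+W$. It changes $\Gamma_{j,i}$ by at most twice the total weight of the entries containing $v$, which is $O(W)$ by the bound on column sums. Since $\sum_i(i+1)\omega_i=\eta^{-2}$, it changes $\Phi$ by $O(W^2/\eta^2)$. Finally, $|\rho_i\Theta_i|$ and $|\Gamma_{j,i}|$ are $O(N)$ on all metrics, so $|\Phi|=O(NW/\eta^2)$.
\end{proof}

It remains to analyze the proxy distances. We need two properties of the map $\soft$.

\begin{lemma}\label{lem:soft}
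Let $Q=\soft(s)$. Put $y(w)=e^{\xi-s(w)}$ if $Q(w)>0$, and $y(w)=0$ otherwise.
\begin{enumerate}
\item[(i)] If $|s(w)-d(u,w)/\rho_j-c_j(w)|\le2$ for all $w$, then $Q\le y\le C\,P_j(u,\cdot)$.
\item[(ii)] If $\tilde Q$ and $\tilde y$ are obtained in the same way from $\tilde s$, then
$$\|Q-\tilde Q\|_1\le2\sum_w\big(y(w)+\tilde y(w)\big)\min\{1,|s(w)-\tilde s(w)|\}.$$
This also holds if the offset $\frac1{2N}$ in the definition of $\soft$ is replaced by zero.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) With $z$ as in Lemma~\ref{lem:P}, the ratio $e^{\xi-s(w)}/z(u,w)$ is within a factor $e^3$ of $e^{\xi-\xi_u}$. Also $\sum_wz(u,w)\ge1$. If $\xi-\xi_u\ge3+\ln2$, the entries of $Q$ would sum to at least $2-\frac12$. So $e^{\xi-s(w)}\le2e^6z(u,w)$. If $Q(w)>0$, this forces $z(u,w)\ge1/(4e^6N)\ge2\kappa$. Then $P_j(u,w)\ge z(u,w)/2\ge y(w)/C$.

(ii) By symmetry assume $\tilde\xi\ge\xi$. If $Q(w)>0$, then
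$$Q(w)-\tilde Q(w)\le y(w)\big(1-e^{s(w)-\tilde s(w)}\big)\le y(w)\min\{1,|s(w)-\tilde s(w)|\}.$$
Now use $\|Q-\tilde Q\|_1=2\sum_w(Q(w)-\tilde Q(w))^+$.
\end{proof}

Write each table entry as its true value $D$ plus an error, which is at most $\eps\rho_i$ in absolute value. The true values in~\eqref{eq:h} telescope, and we get
\begin{equation}\label{eq:split}
h_j(u,w)=\sum_{i>j}\alpha_{j,i}\sum_xQ_i(x)\,d(x,w)+\nu_j(w),\qquad\alpha_{j,i}=\eta(1-\eta)^{i-j-1}\le2\eta\,\frac{\omega_i}{\omega_j}.
\end{equation}
Here $\sum_{i>j}\alpha_{j,i}=1$, and $\nu_j(w)$ is the right side of~\eqref{eq:h} with the errors in place of the table entries. Clearly $|\nu_j(w)|\le2\eps\rho_j$. Suppose that $(Q_i)$ is replaced by another sequence $(\tilde Q_i)$ while the metric and tables stay the same. Each $Q_i$ occurs only in the terms of scales $i-1$ and $i$, so
\begin{equation}\label{eq:noise}
|\nu_j(w)-\tilde\nu_j(w)|\le5\eps\sum_{i>j}\frac{\omega_i}{\omega_j}\,\rho_i\|Q_i-\tilde Q_i\|_1.
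\end{equation}

\begin{lemma}\label{lem:exist}
The solution required in line 4 exists. Every such solution has $|h_j(u,w)-d(u,w)|\le\delta\rho_j/4$ for all $j\ge0$ and $w\in V^+$.
\end{lemma}
\begin{proof}
Let $\mathcal X$ be the set of sequences of probability vectors with $Q_i\le C\,P_i(u,\cdot)$ for all $i\ge1$. It is non-empty, convex and compact in the product topology. For a sequence in $\mathcal X$, each $Q_i$ is supported within distance $r_i$ of $u$. So~\eqref{eq:split} gives
$$|h_j(u,w)-d(u,w)|\le(\eta W+2\eps)\rho_j\le\delta\rho_j/4.$$
Hence $s_j$ satisfies the hypothesis of Lemma~\ref{lem:soft}(i), and \eqref{eq:h} and \eqref{eq:Q} define a map from $\mathcal X$ to itself. This map is continuous because the series in~\eqref{eq:h} converges uniformly. By the Schauder--Tychonoff theorem it has a fixed point.
\end{proof}

This proves Theorem~\ref{thm:track}(a). The last two lemmas each compare two solutions of \eqref{eq:h} and \eqref{eq:Q}. The first compares two points in the same step, and the second compares two steps for the same point.

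\begin{lemma}\label{lem:pair}
Theorem~\ref{thm:track}(b) holds.
\end{lemma}
\begin{proof}
Let $g=d(a,b)$, and let $Q_i^a$ and $Q_i^b$ be the solutions chosen for $a$ and $b$. Let $k\ge1$ be the least index with $\rho_k<4g$, and put $\gamma=\omega_{k-1}$. If $g=0$, take $k=\infty$ and $\gamma=0$. Define
$$\Delta_i=\rho_i\|Q_i^a-Q_i^b\|_1\ \text{ for }1\le i<k,\qquad\Delta_i=2\rho_i\ \text{ for }i\ge k,\qquad U=\sum_{i\ge1}\omega_i\Delta_i<\infty.$$
Consider $\sum_x(Q_i^a(x)-Q_i^b(x))\,d(x,w)$. For $i<k$, both supports lie within $r_i+g\le2r_i$ of $a$. Subtracting the constant $d(a,w)$ from $d(x,w)$ shows that the sum is at most $2W\Delta_i$ in absolute value. For $i\ge k$, the sum is within $2r_i=W\Delta_i$ of $d(a,w)-d(b,w)$. For $0\le j<k$ we have $\sum_{i\ge k}\alpha_{j,i}=\gamma/\omega_j$. So \eqref{eq:split} and \eqref{eq:noise} give
\begin{equation}\label{eq:pair}
\Big|h_j(a,w)-h_j(b,w)-\frac\gamma{\omega_j}\big(d(a,w)-d(b,w)\big)\Big|\le(4\eta W+5\eps)\frac U{\omega_j}=\frac{\theta U}{\omega_j}.
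\end{equation}

Now let $1\le j<k$, so that $g\le\rho_j/4$. If $w$ is within $\rho_j/4$ of $a$ or of $b$, then $h_j(a,w)$ and $h_j(b,w)$ are both at most $3\rho_j/4$. In that case $s_j(w)$ is the same for $a$ and $b$. For any other $w$, the two values of $s_j(w)$ differ by at most $(\gamma g+\theta U)/(\omega_j\rho_j)$, by~\eqref{eq:pair}. Lemma~\ref{lem:soft} then gives
$$\omega_j\Delta_j\le2C\big(\out_j(a)+\out_j(b)\big)(\gamma g+\theta U).$$
The scales $i\ge k$ contribute at most $4\gamma\rho_k\le16\gamma g$ to $U$. By Lemma~\ref{lem:growth},
$$U\le4CG(\gamma g+\theta U)+16\gamma g.$$
Since $4CG\theta\le1/4$, we get $U\le16CG\gamma g$, that is, $\theta U\le\delta\gamma g$. The lemma is now the case $j=0$ of~\eqref{eq:pair}.
\end{proof}

\begin{lemma}\label{lem:move}
In every step, $\sum_u\mov(u)\le O(W^2/\eps)\cdot\gain$.
\end{lemma}
\begin{proof}
Fix $u$. This time let $\Delta_i=\rho_i\|Q_i-Q_i'\|_1$ and $U=\sum_{i\ge1}\omega_i\Delta_i$. We pass from $h_j'$ to $h_j$ in~\eqref{eq:h} by changing first the tables and then the vectors $Q_i$.

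\smallskip\noindent{\bf One scale.}
Let $\chi_j(w)$ be the absolute change caused by the tables. Since $Q_i'\le C\,P_i'(u,\cdot)$,
\begin{equation}\label{eq:chi}
\omega_j\sum_w\pi_j'(u,w)\,\chi_j(w)\le C^2\sum_{i\ge j}\omega_i\,e_{j,i}(u).
\end{equation}
For the second change the tables are the new ones, so we use \eqref{eq:split} and \eqref{eq:noise} with the new metric. By~\eqref{eq:m},
$$\Big|\sum_x(Q_i(x)-Q_i'(x))\,d(x,w)\Big|\le\sum_x|Q_i(x)-Q_i'(x)|\,d(u,x)\le W\Delta_i+C\,m_i(u).$$
As $2\eta C\le1$, we obtain
\begin{equation}\label{eq:dh}
|h_j(u,w)-h_j'(u,w)|\le\chi_j(w)+b_j+v_j,
\end{equation}
where
$$b_j=\sum_{i>j}\frac{\omega_i}{\omega_j}\,m_i(u),\qquad v_j=\theta\sum_{i>j}\frac{\omega_i}{\omega_j}\,\Delta_i\le\min\Big\{\frac{\theta U}{\omega_j},\frac{\rho_j}2\Big\}.$$
The last bound uses $\Delta_i\le2\rho_i$. Collect the terms that come directly from updates in
$$R_j(u)=\sum_{w\in V^+}\pi_j'(u,w)\chi_j(w)+b_j+\rho_j\sum_{w\in V}\pi_j'(u,w)\,|c_j(w)-c_j'(w)|+m_j(u).$$

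Let $j\ge1$. If $d'(u,w)\le\rho_j/4$, then $h_j'(u,w)\le\rho_j/2$. Since $v_j\le\rho_j/2$, the quantity $\max\{\rho_j,h_j(u,w)\}$ then changes by at most $\chi_j(w)+b_j$. So $v_j$ matters only on a set of $P_j'(u,\cdot)$-mass $\out_j'(u)$. Apply Lemma~\ref{lem:soft}, and bound $P_j$ by $P_j'+|P_j-P_j'|$. This gives
$$\Delta_j\le4C\sum_wP_j'(u,w)\,\rho_j|s_j(w)-s_j'(w)|+2C\,m_j(u)\le4C\big(\out_j'(u)\,v_j+R_j(u)\big).$$

\smallskip\noindent{\bf Combining across scales.}
Multiply by $\omega_j$ and sum over $j\ge1$. By Lemma~\ref{lem:growth}, $U\le4CG\theta U+4C\sum_j\omega_jR_j(u)$. Therefore $U\le8C\sum_j\omega_jR_j(u)$.

At scale $0$, Lemmas~\ref{lem:P} and~\ref{lem:exist} give $q(u,w)\le e^{5/2}z(u,w)\le13\,\pi_0(u,w)$, and the same holds for $q'$ and $\pi_0'$. Using $\pi_0'(u,o)=1$, \eqref{eq:m} and \eqref{eq:dh}, we get
$$\mov(u)\le O(1/\rho)\cdot\big(R_0(u)+\theta U\big)\le O(W)\sum_{j\ge0}\omega_jR_j(u).$$

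Finally we sum over $u$. By~\eqref{eq:chi}, the first terms of the $R_j(u)$ contribute $O(W/\eps)\cdot\gain$ to $\sum_u\sum_j\omega_jR_j(u)$. Next, $\sum_j\omega_jb_j=\sum_ii\,\omega_im_i(u)$. The column sums of $\pi_j'$ over $V$ are at most $W+1$, and $\|c_j-c_j'\|_1\le\sum_um_j(u)/r_j$. So the price terms at scale $j$ sum to at most $2\sum_um_j(u)$. Hence all terms other than the first contribute $O(1)\cdot\gain$.
\end{proof}

By Lemmas~\ref{lem:gain} and~\ref{lem:move}, the left side of Theorem~\ref{thm:track}(c) is at most $B+N$ times
$$O\Big(\frac{W^4}{\eps\eta^2}\Big)=O\Big(\frac{W^6G^3}{\delta^3}\Big)=O(\delta^{-3}\log^{16}N),$$
since $W=O(\log^2N)$ and $G=O(L\log L)$. This completes the proof of Theorem~\ref{thm:track}, and with it Theorem~\ref{thm:main}.

\section{Applications}\label{sec:apps}
\subsection{Fully Dynamic Recoloring}
In online recoloring~\cite{AMPT22}, vertices are jobs, colors are machines, and an edge joins two jobs that may not share a machine. We consider two colors in the fully dynamic setting. Step $t$ presents an arbitrary bipartite graph on a fixed set of $n$ vertices. The algorithm must color it properly and pays one unit for each recolored vertex. This includes edge insertions and deletions, as well as the model in which only the most recent edge must be properly colored. Let $\OPT$ be the least possible number of recolorings.

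\begin{theorem}\label{thm:color}
There is a randomized algorithm for fully dynamic $2$-recoloring with expected cost $O(\log^{16}n)\cdot(\OPT+n)$.
\end{theorem}
\begin{proof}
Use one variable per vertex. Represent each current edge $\{u,v\}$ by the hard clauses $x_u\vee x_v$ and $\bar x_u\vee\bar x_v$, and apply Theorem~\ref{thm:main}.
\end{proof}

With finite clause weights, the same bound holds on arbitrary graphs when monochromatic edges are allowed at a penalty. A vertex with a positive integer recoloring cost can be replaced by that many variables, tied together by hard equalities. The bound then holds with $n$ replaced by the sum of these costs.

\subsection{Dynamic Cuts with Competitive Recourse}
We use the notion of competitive recourse from~\cite{BBLS23}, where recourse now counts the vertices that change sides. Step $t$ presents a directed graph on a fixed set of $n$ vertices, with capacities, a source, a sink and a budget $b_t$. The budget is at least the minimum cut value. Let $\OPT$ be the least recourse of any sequence of source--sink cuts whose capacities are within the budgets.

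\begin{theorem}\label{thm:cut}
For every $\epsilon\in(0,1]$, an online algorithm can maintain a cut of expected capacity at most $(1+\epsilon)b_t$ in each step, with expected recourse $O(\epsilon^{-3}\log^{16}n)\cdot(\OPT+n)$. If every $b_t$ is the minimum cut value, it can maintain an exact minimum cut with expected recourse $O(\log^{16}n)\cdot(\OPT+n)$.
\end{theorem}
\begin{proof}
Let $V$ be the vertex set. A cut labels each vertex by its side, and $o$ has the label of the source side. Let $K_t$ be the convex hull of the metrics of the cuts within budget, and let $\lambda_t=0$. Run Theorem~\ref{thm:track} with $\delta=\epsilon/6$. Draw $\vartheta$ uniformly from $[\delta,1-\delta]$ once, and let the source side be $\{u:h(u,o)<\vartheta\}$. By (a), this set contains the source and not the sink.

With $\viol$ as in~\eqref{eq:viol}, the capacity-weighted sum of $\viol(a,b)$ over all arcs $(a,b)$ is at most $b_t$. We have $d(a,b)=\viol(a,b)+\viol(b,a)$ and $d(b,o)-d(a,o)=\viol(a,b)-\viol(b,a)$. So (b) gives
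$$h(b,o)-h(a,o)\le\gamma\big((1+\delta)\viol(a,b)-(1-\delta)\viol(b,a)\big)\le(1+\delta)\viol(a,b).$$
Thus the arc is cut with probability at most $\frac{1+\delta}{1-2\delta}\viol(a,b)\le(1+\epsilon)\viol(a,b)$. A vertex $u$ changes sides with probability at most $|h(u,o)-h'(u,o)|/(1-2\delta)\le\mov(u)$. Now apply (c).

For the second claim, fix a maximum flow in each step. The source sides of minimum cuts are exactly the sets that contain the source, avoid the sink, and have no outgoing residual arc~\cite{PQ80}. These conditions are hard clauses with at most two literals, so Theorem~\ref{thm:main} applies.
\end{proof}

The tracking theorem also handles any number of labels. In weighted correlation clustering, each pair of vertices has a penalty in $[0,\infty]$ for being separated and another for being together. Multicut is the case in which terminal pairs have an infinite penalty for being together and other pairs have none. Step $t$ presents new penalties and a finite budget $b_t$ that some clustering meets. A clustering is stored as a labeling, and recourse counts label changes. Again $\OPT$ is the least recourse of a sequence that meets the budgets.

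\begin{theorem}\label{thm:cc}
An online algorithm can maintain a clustering with expected penalty $O(\log^2n)\cdot b_t$ in each step, with expected recourse $O(\log^{16}n)\cdot(\OPT+n)$.
\end{theorem}
\begin{proof}
Give $o$ a label that no vertex uses. Let $K_t$ be the convex hull of the metrics of the clusterings within budget, let $\lambda_t=0$, and take $\delta=1$. Draw independent rate-one exponentials $E_w$ once, conditioned on all of them lying in $[e^{-W/2},e^{W/2}]$. This event has probability at least $1/2$. Label $u$ by the vertex $w$ that minimizes $E_w/q(u,w)$.

Before conditioning, two positive probability vectors $q_1,q_2$ both select $w$ with probability
$$\Big(\sum_v\max\Big\{\frac{q_1(v)}{q_1(w)},\frac{q_2(v)}{q_2(w)}\Big\}\Big)^{-1}\ge\frac{\min\{q_1(w),q_2(w)\}}{\sum_v\max\{q_1(v),q_2(v)\}}.$$
Summing over $w$, they disagree with probability at most $\|q_1-q_2\|_1$. Conditioning at most doubles this. By Lemma~\ref{lem:soft}(ii) with zero offset, $u$ changes its label with probability at most $4\,\mov(u)$. The recourse bound follows from (c).

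By (b), $|h(a,w)-h(b,w)|\le2d(a,b)$ for all $w$. So the same argument shows that $a$ and $b$ are separated with probability at most $16\,d(a,b)/\rho=O(W)\cdot d(a,b)$.

The label $w$ of $u$ has $p(u,w)\ge e^{-W}p(u,u)$. By~\eqref{eq:tail}, $d(u,w)\le(2W+2)/(8W)\le1/3$. Hence $a$ and $b$ can share a label only if $d(a,b)\le2/3$, and they do so with probability at most $3(1-d(a,b))$. The expected penalty is therefore at most $O(W)$ times the penalty of $d$, which is at most $b_t$.
\end{proof}

\end{document}
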